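\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}

\newcommand{\real}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{remark}{{\it Remark}}[section]

\title{Linear Programming in Matrix Multiplication Time by Multi-Adaptive Time-Stepping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a linear program with $n$ variables can be solved to accuracy $\delta$ with $O(\log(n/\delta))$ matrix inversions and $O(n^2\log n)$ further operations per inversion. The algorithm is deterministic and uses $O((n^\omega+n^2\log n)\log(n/\delta))$ operations, whatever the exponent $\omega$ of matrix multiplication. This removes the terms $n^{2.5-\alpha/2}$ and $n^{2+1/18}$ that have separated linear programs from linear systems. For programs with $d$ constraints, a randomized variant needs only $\Ot(nd)$ further operations per inversion, and it gives polynomial improvements for sparse programs already at the published value of $\omega$. Each long step is computed by integrating an ODE with individual time-steps for the components. An energy estimate bounds their total number by $O(n\log n)$.
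\end{abstract}

\begin{keywords}
linear programming, matrix multiplication time, interior-point methods, multi-adaptivity, individual time-steps, monotone complementarity problems
\end{keywords}

\begin{AMS}
90C05, 90C51, 90C33, 68Q25, 65L50
\end{AMS}

\section{Introduction}

The subject of this paper is the cost of solving the linear program
\begin{equation}
  \mbox{minimize } \ip{c}{x} \quad \mbox{subject to } Ax=b,\ x\ge0,
  \label{eq:lp}
\end{equation}
where $A\in\real^{d\times n}$ has rank $d$, $b\in\real^d$, and $c\in\real^n$. We assume that there is an optimal solution $x^*$ with $\|x^*\|_1\le R$ for a given $R>0$. For $0<\delta\le1/2$, we call $x$ a \emph{$\delta$-solution} if
\begin{equation}
  x\ge0,\qquad \ip{c}{x}\le\ip{c}{x^*}+\delta R\|c\|_\infty,\qquad
  \|Ax-b\|_1\le\delta R\|A\|_1,
  \label{eq:delta}
\end{equation}
where $\|A\|_1$ is the largest $\ell^1$-norm of a column.

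Let $\omega\ge2$ be any number such that two $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. One may take $\omega=2.372$ \cite{alman}. Linear systems are a special case of (\ref{eq:lp}), and $O(n^\omega)$ is the best bound known for solving a dense one. It is therefore natural to ask whether linear programs can be solved at essentially the same cost.

This question has guided the work on interior-point methods since Karmarkar \cite{karmarkar} and Renegar \cite{renegar}. We quote bounds without the factor $\log(1/\delta)$ and without factors $n^{o(1)}$. Vaidya \cite{vaidya} obtained $n^{2.5}$. Cohen, Lee, and Song \cite{cls} obtained $n^\omega+n^{2.5-\alpha/2}+n^{2+1/6}$, where $\alpha$ is the dual exponent of matrix multiplication, and van den Brand \cite{brand} made this bound deterministic. Jiang, Song, Weinstein, and Zhang \cite{jswz} improved it to
\begin{equation}
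  n^\omega+n^{2.5-\alpha/2}+n^{2+1/18}.
  \label{eq:jswz}
\end{equation}
The first term dominates for the published values of $\omega$ and $\alpha$, but not for all possible values. In particular, (\ref{eq:jswz}) leaves a polynomial gap between linear programs and linear systems if $\omega=2$. For programs with few constraints, the best bounds known to us are $\sqrt d\,(\nnz(A)+d^2)$ \cite{ls} and $nd+d^{2.5}$ \cite{blss,bllsssw}, where $\nnz(A)$ is the number of nonzero entries. We prove that the last two terms of (\ref{eq:jswz}) can be dropped. For sparse programs we also replace $d^{2.5}$ by $d^\omega$.

The idea comes from the multi-adaptive Galerkin methods of Logg \cite{logg}. There, each component of an ODE has its own sequence of time-steps, chosen from a computed residual and a computed weight, and the components are synchronized only at the ends of time-slabs. Energy is controlled on such partitions by testing the equations with the derivative of the solution. We design an ODE whose solution over one slab reduces the duality gap by a constant factor. A few of its components may need very short steps. Nevertheless, an energy argument of the same kind shows that the average component needs only $O(\log n)$ steps.

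Section \ref{sec:features} summarizes the results, and section \ref{sec:comparison} relates the method to earlier ones. The method is defined in section \ref{sec:method}, and its energy estimate is proved in section \ref{sec:properties}. In section \ref{sec:analysis} we deduce the progress made in a slab, the number of time-steps, and the total work. The starting point and a sampling procedure are described in the appendix.

\section{Key features}
\label{sec:features}

Throughout, $\Ot$ hides powers of $\log n$.

\subsection{Individual time-steps}
One iteration consists of a slab $(0,T]$ with $T=O(\log n)$. Each index $i$ has its own partition of the slab. At each of its nodes, one pair of weights is reevaluated and one column of a fixed matrix is read. There are $O(n\log n)$ nodes in all.

\subsection{One inversion per slab}
The matrix is computed at the beginning of the slab and is never updated. Each slab multiplies the duality gap by at most $4/5$, so $O(\log(n/\delta))$ matrices are computed in total.

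\subsection{Work}
Theorem \ref{th:total} gives a $\delta$-solution at a cost of $\log(n/\delta)$ times any of the following:
\begin{align}
  &O(n^\omega+n^2\log n), &&\mbox{deterministically;} \label{eq:w1}\\
  &O(nd^{\omega-1})+\Ot(nd), &&\mbox{in expectation;} \label{eq:w2}\\
  &O(d^\omega+d\,\nnz(A))+\Ot(nd), &&\mbox{in expectation;} \label{eq:w3}\\
  &\Ot\big(n^{3-1/(\omega-1)}\big), &&\mbox{in expectation, if } \nnz(A)=\Ot(n). \label{eq:w4}
\end{align}
The bound (\ref{eq:w1}) answers the question of the introduction for every $\omega$. At $\omega=2.372$ it improves the exponent of no earlier bound for dense square programs, but the other three bounds give polynomial gains there. Write $n=d^a$.
\begin{itemize}
\item The bound (\ref{eq:w2}) is below all the bounds quoted above for $1<a<1.12$.
\item If the columns of $A$ have $\Ot(1)$ nonzero entries on average, then (\ref{eq:w3}) equals $\Ot(nd+d^\omega)$. This is below the quoted bounds for $1<a<1.5$.
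\item The exponent in (\ref{eq:w4}) is less than $2.28$. It is less than $\omega$ whenever $\omega>2$.
\end{itemize}

\subsection{Model of computation}
We count exact operations on real numbers: arithmetic, comparisons, square roots, exponentials, and logarithms. The randomized algorithms may also draw uniform random numbers, and their output is always correct. We do not analyze rounding errors or bit complexity. This matters in particular for (\ref{eq:w4}), which relies on an algebraic inversion algorithm. We also leave open whether $\Ot(nd+d^\omega)$ is attainable for dense $A$.

\subsection{Other problems}
The analysis uses only the monotonicity of the linear constraints. It therefore covers monotone linear complementarity problems, including those arising from convex quadratic programs, once a suitable starting point is given; see Theorem \ref{th:det}.

\section{Comparison with standard interior-point methods}
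\label{sec:comparison}

The methods behind (\ref{eq:jswz}) take about $\sqrt n$ Newton steps to halve the duality gap. They rescale individual variables lazily, as Karmarkar already did, and every rescaling changes the projection matrix. The extra terms in (\ref{eq:jswz}) are the cost of maintaining that matrix.

We keep the projection fixed while the gap falls by a constant factor. During this time a variable may grow by a factor of order $n$, which makes the ODE stiff in that component. With a common time-step, our estimates would only guarantee $\Ot(n)$ matrix-vector products, or $\Ot(n^3)$ operations. With individual steps, the work is governed by the sum of the variables, and this sum is controlled by the duality gap.

Several ingredients have been used before.
\begin{itemize}
\item The scaling and the wide neighborhood are standard \cite{wright,kmny}.
\item Alternating between a projection and a first-order procedure is the plan of the methods of Chubanov \cite{chubanov} and Pe\~na and Soheili \cite{pena}.
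\item Exponential weights on accumulated primal and dual violations go back at least to Grigoriadis and Khachiyan \cite{gk}. Koufogiannakis and Young \cite{ky} combine them with nonuniform increments for packing and covering problems.
\item The bounds of Carmon, Jin, Sidford, and Tian \cite{cjst} for matrix games depend on the Euclidean norms of rows and columns, which are at most one for a projection. This suggested to us that a long step should cost $\Ot(n^2)$. We do not use their algorithm.
\item Updating a component when it has moved by a fixed amount is the principle of quantized-state integration \cite{kofman}.
\item Sketches have been used to locate large residuals in \cite{blss}.
\end{itemize}
As far as we know, the ODE (\ref{eq:ode}), its discrete energy estimate, and the resulting bounds are new. Sparse linear systems and $p$-norm regression problems have been solved in less than $n^\omega$ time, even in bit complexity \cite{pv,gpv}. We know of no earlier operation count below $n^\omega$ for general sparse linear programs.

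\section{The multi-adaptive method}
\label{sec:method}

We first scale the problem, and then define the ODE and its discretization. Let $n\ge2$, and let $\|\cdot\|$ be the Euclidean norm.

\subsection{Scaling}

Let $\cM\subset\real^n\times\real^n$ be an affine subspace of dimension $n$ which is \emph{monotone}, meaning that $\ip{x-x'}{s-s'}\ge0$ for all $(x,s),(x',s')\in\cM$. For (\ref{eq:lp}) we take
\begin{equation}
  \cM=\{(x,s): Ax=b,\ c-s\in\mathrm{range}(A^\top)\}.
  \label{eq:M}
\end{equation}
In this case, if $(x,s)\in\cM$ is nonnegative, then $\ip{c}{x}$ exceeds the optimal value by at most the duality gap $\ip{x}{s}$. We write $\mu=\ip{x}{s}/n$ and work in the neighborhood
\[
  \cN=\{(x,s)\in\cM: x>0,\ s>0,\ x_is_i\ge\mu/16 \mbox{ for all } i\}.
\]

Fix $(x,s)\in\cN$, and put $v_i=\sqrt{x_is_i/\mu}$ and $D=\mathrm{diag}(x_i/v_i)$. Then
\begin{equation}
  x=Dv,\qquad s=\mu D^{-1}v,\qquad \|v\|^2=n,\qquad v_i\ge1/4.
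  \label{eq:v}
\end{equation}
The feasible directions form the $n$-dimensional linear space
\[
  \cL=\{(p,q): (x+Dp,\ s+\mu D^{-1}q)\in\cM\},
\]
on which $\ip{p}{q}\ge0$. If $(p,q)\in\cL$ and $p+q=0$, then $-\|p\|^2\ge0$, so $p=q=0$. Thus every $g\in\real^n$ has a unique decomposition $g=p+q$ with $(p,q)\in\cL$. We define the matrix $P$ by $q=Pg$. For (\ref{eq:M}) it is the orthogonal projection
\begin{equation}
  P=\hat A^\top B,\qquad\mbox{where } \hat A=AD,\quad B=(\hat A\hat A^\top)^{-1}\hat A.
  \label{eq:P}
\end{equation}

\subsection{The differential equation}

We consider $X,Y:[0,T]\to\real^n$ with $X(0)=Y(0)=0$ and
\begin{equation}
  \dot X=v+(I-P)g,\qquad \dot Y=v+Pg,\qquad g=u+w-2v,
  \label{eq:ode}
\end{equation}
where
\begin{equation}
  u_i=\tfrac12+\psi_i,\qquad w_i=\tfrac12+\varphi_i.
  \label{eq:uw}
\end{equation}
In the continuous problem, $\varphi_i=e^{-X_i}$ and $\psi_i=e^{-Y_i}$. The averages $X/t$ and $Y/t$ are candidates for the scaled primal variable and dual slack. The exponentials penalize negative entries, and the constants $\frac12$ keep the next iterate in $\cN$. We take
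\begin{equation}
  T=200+32\ln(2n)
  \label{eq:T}
\end{equation}
and define the next iterate by
\begin{equation}
  x^+=\tfrac12\big(x+DX(T)/T\big),\qquad
  s^+=\tfrac12\big(s+\mu D^{-1}Y(T)/T\big).
  \label{eq:next}
\end{equation}

\subsection{Discretization}

For each $i$, divide $(0,T]$ into intervals $I_{ij}=(t_{i,j-1},t_{ij}]$ of lengths $k_{ij}$. The discrete solution is defined by (\ref{eq:ode}) and (\ref{eq:uw}) with the piecewise constant weights
\begin{equation}
  \varphi_i(t)=e^{-X_i(t_{i,j-1})},\qquad \psi_i(t)=e^{-Y_i(t_{i,j-1})},\qquad t\in I_{ij}.
  \label{eq:frozen}
\end{equation}
Thus each nonlinear term is sampled on its own partition, while the linear coupling is integrated exactly. The method is explicit, and $X$ and $Y$ are continuous and piecewise linear. From now on all symbols refer to the discrete solution.

Since $\dot X+\dot Y=u+w$, we may define the \emph{residual} $r$ by
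\begin{equation}
  r=u-\dot X=\dot Y-w.
  \label{eq:r}
\end{equation}
It vanishes precisely when $(u-v,w-v)\in\cL$.

\subsection{Choosing the time-steps}
\label{sec:steps}

We call the partitions \emph{admissible} if, for every $I_{ij}$ and all $t\in I_{ij}$,
\begin{align}
  &(t-t_{i,j-1})(u_i+w_i)\le\tfrac14, \label{eq:C1}\\
  &X_i(t)\ge X_i(t_{i,j-1})-1,\qquad Y_i(t)\ge Y_i(t_{i,j-1})-1. \label{eq:C2}
\end{align}
The \emph{deterministic method} ends each interval at the first time that equality holds in (\ref{eq:C1}) or (\ref{eq:C2}), or at $T$.

\section{Basic properties of the method}
\label{sec:properties}

We now establish feasibility and an energy estimate. Write
\[
  p=\dot X-v,\qquad q=\dot Y-v,\qquad Z=X+Y.
\]

\subsection{Feasibility}

The linear constraints are preserved exactly, whatever the time-steps.

\begin{lemma}
\label{lem:feasible}
For all $t$ we have $(X-tv,Y-tv)\in\cL$ and $Z_i(t)\ge t$. Moreover,
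\begin{equation}
  0\le\ip{X-tv}{Y-tv}\le t\int_0^t\ip{p}{q}\,dt'.
  \label{eq:jensen}
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:ode}), $(p,q)\in\cL$ at all times, and $\dot Z_i=u_i+w_i\ge1$. Integration gives the first two claims. The quadratic form $\ip{p}{q}$ is nonnegative on $\cL$ and hence convex there, so (\ref{eq:jensen}) follows from Jensen's inequality.
\end{proof}

\subsection{An energy identity}

Pairing the weights with the derivative of the solution gives an identity in which the residual appears as a dissipation.

\begin{lemma}
\label{lem:identity}
Between the nodes,
\begin{equation}
  \ip{\varphi}{\dot X}+\ip{\psi}{\dot Y}
  =\ip{v}{\dot Z}+\ip{p}{q}+\ip{\varphi}{\psi}+\|r\|^2-\tfrac54n.
  \label{eq:identity}
\end{equation}
\end{lemma}

\begin{proof}
We evaluate $S=\ip{w}{\dot X}+\ip{u}{\dot Y}-\ip{u}{w}$ in two ways. Substituting $u=\dot X+r$ and $w=\dot Y-r$ gives $S=\ip{\dot X}{\dot Y}+\|r\|^2$. Since $p+q=\dot Z-2v$ and $\|v\|^2=n$,
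\[
  \ip{\dot X}{\dot Y}=n+\ip{v}{p+q}+\ip{p}{q}=\ip{v}{\dot Z}+\ip{p}{q}-n.
\]
On the other hand, (\ref{eq:uw}) and $\dot Z_i=1+\varphi_i+\psi_i$ give
\begin{align*}
  S&=\ip{\varphi}{\dot X}+\ip{\psi}{\dot Y}+\tfrac12\sum_i\dot Z_i
     -\ip{\varphi}{\psi}-\tfrac12\sum_i(\varphi_i+\psi_i)-\tfrac14n\\
   &=\ip{\varphi}{\dot X}+\ip{\psi}{\dot Y}-\ip{\varphi}{\psi}+\tfrac14n.
\end{align*}
Comparing the two expressions proves (\ref{eq:identity}).
\end{proof}

\subsection{Stability}

Define the energy
\[
  E(t)=\sum_{i=1}^n\big(e^{-X_i(t)}+e^{-Y_i(t)}\big)+\ip{v}{Z(t)}.
\]
All its terms are nonnegative by Lemma \ref{lem:feasible}. The error made by freezing the weights is a sum of local contributions, and each of them can be absorbed by the dissipation on the same interval.

\begin{theorem}
\label{th:energy}
If the partitions are admissible up to time $t$, then
\begin{equation}
  E(t)+\int_0^t\Big(\ip{p}{q}+\tfrac12\|r\|^2\Big)\,dt'\le2n+\tfrac32nt.
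  \label{eq:energy}
\end{equation}
\end{theorem}

\begin{proof}
Cut all partitions at $t$. Consider one interval $I=I_{ij}$, of length $k$, and drop the index $i$. Let $\Delta X$ and $\Delta Y$ be the increments over $I$. By (\ref{eq:C2}) both are at least $-1$, and $e^{-z}\le1-z+z^2$ for $z\ge-1$. The increment of $e^{-X}+e^{-Y}$ over $I$ therefore satisfies
\begin{equation}
  \varphi(e^{-\Delta X}-1)+\psi(e^{-\Delta Y}-1)
  \le-\int_I(\varphi\dot X+\psi\dot Y)\,dt'+\varphi(\Delta X)^2+\psi(\Delta Y)^2.
  \label{eq:local}
\end{equation}
Put $\rho=\int_Ir\,dt'$, so that $\rho^2\le k\int_Ir^2\,dt'$. By (\ref{eq:r}),
\begin{equation}
  \Delta X=ku-\rho,\qquad \Delta Y=kw+\rho.
  \label{eq:increments}
\end{equation}
We have $u^2\le2\psi^2+\frac12$ and $w^2\le2\varphi^2+\frac12$. Also, $k(\varphi+\psi)\le\frac14$ by (\ref{eq:C1}). Hence
\begin{align*}
  \varphi(\Delta X)^2+\psi(\Delta Y)^2
  &\le2k^2(\varphi u^2+\psi w^2)+2(\varphi+\psi)\rho^2\\
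  &\le2k^2(\varphi+\psi)\big(2\varphi\psi+\tfrac12\big)+2k(\varphi+\psi)\int_Ir^2\,dt'\\
  &\le\int_I\big(\varphi\psi+\tfrac14+\tfrac12r^2\big)\,dt'.
\end{align*}
Insert this in (\ref{eq:local}) and sum over all intervals of all components. By Lemma \ref{lem:identity},
\begin{align*}
  \sum_i\big(e^{-X_i(t)}+e^{-Y_i(t)}\big)-2n
  &\le\int_0^t\Big(-\ip{\varphi}{\dot X}-\ip{\psi}{\dot Y}
      +\ip{\varphi}{\psi}+\tfrac14n+\tfrac12\|r\|^2\Big)\,dt'\\
  &=\int_0^t\Big(-\ip{v}{\dot Z}-\ip{p}{q}-\tfrac12\|r\|^2+\tfrac32n\Big)\,dt'.
\end{align*}
Since $Z(0)=0$, this is (\ref{eq:energy}).
\end{proof}

For $t\le T$ the right-hand side of (\ref{eq:energy}) is at most $2nT$. Using $v_i\ge1/4$, we obtain the three bounds
\begin{equation}
  X_i,\,Y_i\ge-\ln(2nT),\qquad
  \sum_iZ_i\le8nT,\qquad
  \int_0^t\|r\|^2\,dt'\le4nT.
  \label{eq:three}
\end{equation}

\section{Complexity analysis}
\label{sec:analysis}

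The first bound in (\ref{eq:three}) gives the positivity of the next iterate. The other two count the time-steps.

\subsection{Progress in one slab}

\begin{theorem}
\label{th:progress}
Let $(x,s)\in\cN$, and let the partitions be admissible. Then the point {\rm(\ref{eq:next})} lies in $\cN$, and $\mu^+=\ip{x^+}{s^+}/n\le\frac45\mu$.
\end{theorem}

\begin{proof}
Put $\xi=X(T)/T$ and $\zeta=Y(T)/T$. By (\ref{eq:v}),
\[
  x^+=x+\tfrac12D(\xi-v),\qquad s^+=s+\tfrac12\mu D^{-1}(\zeta-v).
\]
Lemma \ref{lem:feasible} shows that $(x^+,s^+)\in\cM$ and that $\xi_i+\zeta_i\ge1$. Expanding the scalar product and using (\ref{eq:jensen}) and (\ref{eq:energy}), we find
\begin{align*}
  \frac{n\mu^+}{\mu}
  &=\tfrac12\ip{v}{\xi+\zeta}+\tfrac14\ip{\xi-v}{\zeta-v}\\
  &\le\frac1{2T}\Big(\ip{v}{Z(T)}+\int_0^T\ip{p}{q}\,dt\Big)
  \le\Big(\frac34+\frac1T\Big)n\le\frac45n.
\end{align*}

By (\ref{eq:T}) we have $32\ln(2n)\le T$, and $32\ln T\le T$ since $T\ge200$. Thus $\ln(2nT)\le T/16$, and (\ref{eq:three}) gives $\xi_i,\zeta_i\ge-\frac1{16}$. As $v_i\ge\frac14$, both $x^+$ and $s^+$ are positive. Moreover, $(\xi_i+\frac1{16})(\zeta_i+\frac1{16})\ge0$, so
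\begin{align*}
  \frac{4x_i^+s_i^+}{\mu}=(v_i+\xi_i)(v_i+\zeta_i)
  &\ge v_i^2+\Big(v_i-\frac1{16}\Big)(\xi_i+\zeta_i)-\frac1{256}\\
  &\ge\frac1{16}+\frac3{16}-\frac1{256}>\frac15.
\end{align*}
Hence $x_i^+s_i^+>\mu/20\ge\mu^+/16$.
\end{proof}

\subsection{The number of time-steps}

\begin{theorem}
\label{th:count}
Suppose the partitions are admissible up to some time $t\le T$. Up to that time, at most $32nT$ intervals end with equality in {\rm(\ref{eq:C1}),} and at most $nT$ end with equality in {\rm(\ref{eq:C2}).} Every interval of the second kind satisfies
\begin{equation}
  \int_{I_{ij}}r_i^2\,dt'\ge4.
  \label{eq:drop}
\end{equation}
\end{theorem}

\begin{proof}
On an interval of the first kind, $Z_i$ increases by $\frac14$. Each $Z_i$ is increasing, and $\sum_iZ_i\le8nT$. This gives the first bound.

On an interval of the second kind, $\Delta X=-1$ or $\Delta Y=-1$. Since $u_i,w_i>0$, (\ref{eq:increments}) gives $|\rho|\ge1$. Since $u_i+w_i\ge1$, (\ref{eq:C1}) gives $k_{ij}\le\frac14$. Therefore $\int_{I_{ij}}r_i^2\,dt'\ge\rho^2/k_{ij}\ge4$, and the last bound in (\ref{eq:three}) completes the proof.
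\end{proof}

In the deterministic method every new interval has positive length. By Theorem \ref{th:count} its nodes cannot accumulate. It therefore reaches $T$, with at most $33nT$ nodes in $(0,T)$.

\subsection{Deterministic implementation}

We use the fact that a positive definite $n\times n$ matrix can be inverted in $O(n^\omega)$ operations by block elimination \cite{strassen}. The same then holds for any nonsingular $K$, since $K^{-1}=(K^\top K)^{-1}K^\top$.

\begin{theorem}
\label{th:det}
Let $\cM$ be given by {\rm(\ref{eq:M}),} or let it be a monotone affine space of dimension $n$ given by $Fx+Gs=f$ with $F,G\in\real^{n\times n}$. From a point of $\cN$, the deterministic method reaches a point of $\cN$ whose gap is smaller by a factor $\varepsilon\le1/2$ in
\[
  O\big((n^\omega+n^2\log n)\log(1/\varepsilon)\big)
\]
operations.
\end{theorem}

\begin{proof}
By Theorem \ref{th:progress}, $O(\log(1/\varepsilon))$ slabs suffice. For each slab we compute $P$ in $O(n^\omega)$ operations. In the first case we use (\ref{eq:P}). In the second case $P=(FD-\mu GD^{-1})^{-1}FD$. The inverse exists, because a vector $q$ in the kernel satisfies $(-q,q)\in\cL$ and hence $q=0$.

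During the slab we store $X$, $Y$, and $Pg$. For each $i$ we also store the last node and the values of $X_i$ and $Y_i$ there. Between nodes, $\dot X$ and $\dot Y$ are constant. The next node is thus the minimum of at most $3n$ explicit times, and we can find it and advance $X$ and $Y$ to it in $O(n)$ operations. At a node of component $i$, only the entry $g_i$ changes, so $Pg$ changes by a multiple of column $i$ of $P$. Coinciding nodes are processed one after another. Each node costs $O(n)$ operations, and there are $O(n\log n)$ nodes.
\end{proof}

\subsection{Randomized implementation}

When $d$ is much smaller than $n$, we cannot afford to inspect all components at each node. We keep (\ref{eq:C1}), which only requires a timer, and enforce (\ref{eq:C2}) by random inspection. Component $i$ is given additional nodes at the rate $Lr_i(t)^2$, where
\[
  L=\ln(4nT).
\]
By (\ref{eq:drop}), it is then very unlikely that (\ref{eq:C2}) ever becomes active.

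\begin{theorem}
\label{th:random}
Let $\cM$ be given by {\rm(\ref{eq:M}),} let $(x,s)\in\cN$, and suppose the matrix $B$ in {\rm(\ref{eq:P})} is known. Then a point of $\cN$ with $\mu^+\le\frac45\mu$ can be computed in an expected number of $O(nd\log^6n)$ operations.
\end{theorem}

\begin{proof}
We first describe an ideal process. Let $\Pi_1,\ldots,\Pi_n$ be independent Poisson processes of unit rate, and put $\Lambda_i(t)=L\int_0^tr_i^2\,dt'$. Component $i$ gets a node whenever equality holds in (\ref{eq:C1}) or (\ref{eq:C2}), and also whenever $\Lambda_i$ reaches a point of $\Pi_i$. The partitions are admissible, so $\sum_i\Lambda_i\le4LnT$ by (\ref{eq:three}). Consequently the number of nodes is almost surely finite, and the expected number of random nodes is at most $4LnT$. By Markov's inequality, there are at most $40LnT$ random nodes with probability at least $9/10$.

Suppose that an interval of component $i$ ends with equality in (\ref{eq:C2}). By (\ref{eq:drop}), $\Pi_i$ then has a gap of length at least $4L$ inside $[0,4LnT]$. Such a gap contains one of at most $2nT$ fixed intervals of length $2L$. The probability that this happens for some $i$ is at most
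\[
  2n^2Te^{-2L}=\frac1{8T}\le\frac1{10}.
\]
With probability at least $4/5$, the ideal process therefore never uses (\ref{eq:C2}) and has at most $(32+40L)nT$ nodes.

The algorithm simulates this process without testing (\ref{eq:C2}). It stores the vectors $h=Bg$ and $H=\int_0^th\,dt'$ in $\real^d$. For each $i$ it stores $u_i$, $w_i$, the last node, and the value of $Z_i$ there. With $\hat a_i$ the $i$th column of $\hat A$,
\begin{equation}
  Y_i=tv_i+\ip{\hat a_i}{H},\qquad X_i=Z_i-Y_i,\qquad
  r_i=\ip{\hat a_i}{h}+v_i-w_i.
  \label{eq:implicit}
\end{equation}
Each of these numbers is available in $O(d)$ operations. At a node, $h$ changes by a multiple of one column of $B$, and the timers for (\ref{eq:C1}) are kept in a heap. The random nodes are generated as in section \ref{sec:sampling}. By Lemma \ref{lem:sampling}, with probability at least $3/5$ the simulation reproduces the ideal process and finishes within a fixed budget of $O(nd\log^6n)$ operations.

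We abandon any run that exceeds the budget or divides by zero. After a completed run we compute (\ref{eq:next}) in $O(nd)$ operations. This point lies in $\cM$ in any case, by Lemma \ref{lem:feasible}. We test the inequalities defining $\cN$ and the inequality $\mu^+\le\frac45\mu$, and repeat with new random numbers if the run was abandoned or a test fails. By Theorem \ref{th:progress}, the expected number of runs is at most $5/3$.
\end{proof}

\subsection{The total work}

For (\ref{eq:w4}) we use the following result of Eberly, Giesbrecht, Giorgi, Storjohann, and Villard \cite{eberly}. Let a nonsingular $n\times n$ matrix over a sufficiently large field be given, and suppose that it and its transpose can be applied to a vector in $\Ot(n)$ operations. Then its inverse can be computed by a Las Vegas algorithm in an expected number of $\Ot(n^{3-1/(\omega-1)})$ field operations.

\begin{theorem}
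\label{th:total}
A $\delta$-solution of {\rm(\ref{eq:lp})} can be computed deterministically in
\[
  O\big((n^\omega+n^2\log n)\log(n/\delta)\big)
\]
operations. It can also be computed by a Las Vegas algorithm in an expected number of
\[
  O\Big(\big(\min\{nd^{\omega-1},\ d^\omega+d\,\nnz(A)\}+nd\log^6n\big)\log(n/\delta)\Big)
\]
operations. If $\nnz(A)=\Ot(n)$, then an expected number of $\Ot(n^{3-1/(\omega-1)}\log(n/\delta))$ operations suffices.
\end{theorem}

\begin{proof}
Lemma \ref{lem:start} supplies a program with $n+2$ variables, $d+1$ constraints, and $\nnz(A)+O(n)$ nonzero entries, together with a starting point in $\cN$. It suffices to reduce the gap of this program by a factor $(\delta/n)^{O(1)}$, which takes $O(\log(n/\delta))$ slabs. The first bound now follows from Theorem \ref{th:det}.

For the other bounds we use Theorem \ref{th:random}, and it remains to compute $B$ for each slab. Divide $\hat A$ into $O(n/d)$ square blocks. Then $\hat A\hat A^\top$, its inverse, and $B$ can be computed in $O(nd^{\omega-1})$ operations. Alternatively, both products with $\hat A$ can be formed entry by entry in $O(d(\nnz(A)+n))$ operations, and the inversion costs $O(d^\omega)$.

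Finally, let $\nnz(A)=\Ot(n)$. Extend the symmetric matrix $\hat A\hat A^\top$ by an identity block to order $n+2$. It can be applied to a vector in $\Ot(n)$ operations, so the result of \cite{eberly} gives its inverse. Multiplication by $\hat A$ costs $\Ot(n^2)$. This term and the term $nd\log^6n$ are absorbed, since $3-1/(\omega-1)\ge2$.
\end{proof}

\begin{remark}\rm
Fast matrix multiplication enters only through the computation of $P$ or $B$. Any faster way of computing these matrices for a class of programs gives a faster solver for that class, down to the cost $\Ot(nd)$ of a slab.
\end{remark}

\appendix

\section{Details of the implementation}

We prove the two lemmas used in section \ref{sec:analysis}.

\subsection{The starting point}

The following embedding is of a standard kind; compare \cite{ytm,cls}. Let $\one$ be the vector of ones, and put $\gamma=\delta/(8n)$ and $\bar b=(n/R)b$. Put $\bar c=c/\|c\|_\infty$, with $\bar c=0$ if $c=0$. Consider
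\begin{equation}
  \begin{array}{ll}
  \mbox{minimize} & \gamma\ip{\bar c}{z}+\sigma\\[2pt]
  \mbox{subject to} & Az+(\bar b-A\one)\sigma=\bar b,\quad
    \ip{\one}{z}+\tau=n+1,\quad z,\tau,\sigma\ge0.
  \end{array}
  \label{eq:embed}
\end{equation}
The constraint matrix has full row rank, since $A$ does and $\tau$ occurs only in the last equation.

\begin{lemma}
\label{lem:start}
The program {\rm(\ref{eq:embed})} has an explicit point in $\cN$ with gap at most $2(n+2)$. At any point of $\cN$ with gap at most $\gamma\delta$, the vector $x=(R/n)z$ is a $\delta$-solution of {\rm(\ref{eq:lp}).}
\end{lemma}

\begin{proof}
The point $(z,\tau,\sigma)=(\one,1,1)$ is feasible. Take the multiplier $-1$ for the last equation and $0$ for the others. The dual slack is then $(\one+\gamma\bar c,1,1)$. All products of a variable and its slack lie in $[7/8,9/8]$, which proves the first claim.

The vector $z^*=(n/R)x^*$ extends to a feasible point with $\sigma=0$. If the gap is at most $\gamma\delta$, then
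\[
  \gamma\ip{\bar c}{z}+\sigma\le\gamma\ip{\bar c}{z^*}+\gamma\delta.
\]
Hence $\ip{\bar c}{z}\le\ip{\bar c}{z^*}+\delta$, which gives the bound on the objective in (\ref{eq:delta}). Since $\|z^*\|_1\le n$ and $\|z\|_1\le n+1$, we also get $\sigma\le\gamma(2n+2)\le\delta/2$. Finally,
\[
  Ax-b=-\sigma A\big(x^*-(R/n)\one\big),
\]
and the vector in parentheses has $\ell^1$-norm at most $2R$.
\end{proof}

\subsection{Generating the random nodes}
\label{sec:sampling}

Arrange the indices as the leaves of a binary tree of depth at most $\ell=\lceil\log_2n\rceil$. Identify each vertex with the set $S$ of leaves below it. Let $\Gamma$ be an $m\times n$ matrix with independent random entries $\pm m^{-1/2}$, and let $\Gamma_S$ consist of its columns in $S$. Define
\[
  Q_S=\|\Gamma_Sr_S\|^2,\qquad \eta=1/(2\ell+1).
\]
We call $\Gamma$ \emph{accurate for $r$} if $e^{-\eta}\|r_S\|^2\le Q_S\le e^{\eta}\|r_S\|^2$ at every vertex. For fixed $r$ and $S$, these inequalities fail with probability at most $2\exp(-c_0\eta^2m)$, where $c_0>0$ is an absolute constant \cite{achlioptas}. We can thus choose $m=O(\log^3n)$ so that, for any fixed list of $(32+40L)nT+1$ vectors, $\Gamma$ is accurate for all of them with probability at least $9/10$.

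At each vertex we store the matrix $\Gamma_S\hat A_S^\top$ and the vector $\Gamma_S(v-w)_S$. Summing from the leaves upwards, we obtain all of them in $O(mnd)$ operations. A change of one $w_i$ costs $O(m\ell)$ operations. By (\ref{eq:implicit}), any $Q_S$ can be evaluated in $O(md)$ operations.

Between nodes $r$ is constant, and we generate \emph{proposals} at the rate $3LQ_{\rm root}$. A proposal descends from the root, choosing each child $S$, with sibling $S'$, with probability $Q_S/(Q_S+Q_{S'})$. Let $\lambda_i$ be the resulting rate of proposals at leaf $i$. It is computed along the way as $3LQ_{\rm root}$ times the product of these probabilities. A proposal at $i$ becomes a node with probability $\min\{1,Lr_i^2/\lambda_i\}$.

\begin{lemma}
\label{lem:sampling}
The simulation can be coupled with the ideal process in the proof of Theorem {\rm\ref{th:random}} so that, with probability at least $3/5$, the two agree on $[0,T]$ and the simulation uses $O(nd\log^6n)$ operations.
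\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is accurate for the current $r$. Each branching probability is within a factor $e^{2\eta}$ of $\|r_S\|^2/\|r_{S\cup S'}\|^2$, and these ratios telescope. Therefore
\[
  \lambda_i\ge3e^{-(2\ell+1)\eta}Lr_i^2\ge Lr_i^2,\qquad
  \sum_i\lambda_i=3LQ_{\rm root}\le9L\|r\|^2.
\]
The accepted proposals at $i$ then have exactly the rate $Lr_i^2$, which does not depend on $\Gamma$.

We may consequently draw the ideal process independently of $\Gamma$, and add the rejected proposals at the rates $\lambda_i-Lr_i^2$. This has the law of the simulation up to the first time that $\Gamma$ is inaccurate for the current residual or the ideal process uses (\ref{eq:C2}).

With probability at least $4/5$, the ideal process does not use (\ref{eq:C2}) and has at most $(32+40L)nT$ nodes. Its residuals are independent of $\Gamma$, so a failure of accuracy adds at most $1/10$ to the probability of failure. By (\ref{eq:three}), the expected number of proposals before the coupling ends is at most $36LnT$. More than $360LnT$ of them occur with probability at most $1/10$.

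Outside these events, which have total probability at most $2/5$, there are $O(LnT)=O(n\log^2n)$ nodes and proposals. Each costs $O(\ell md)=O(d\log^4n)$ operations. This proves the bound.
\end{proof}

\end{document}
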